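# On the existence of categorical stable envelopes for tori of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a torus $A$ act on a smooth quasi-projective variety $X$, and fix a chamber whose attracting set is closed. We ask when an object on the fixed locus extends to an object on $X$ that satisfies the support and Newton polytope axioms of a stable envelope. We give a necessary and sufficient condition: an inequality between the repelling weights at the two ends of each invariant curve. When it holds, stable envelopes exist as functors, for coherent sheaves and for matrix factorizations of any $A$-invariant potential. The condition holds for all symmetric actions. We deduce the existence of stable envelopes in critical $K$-theory for symmetric varieties that need not be GIT quotients, a semiorthogonal decomposition, and a categorical triangle lemma.

All varieties are over $\mathbb C$.

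## Introduction

Let a torus $A$ act on a smooth variety $X$. Each component $F$ of the fixed locus has an attracting cell $X_F^+$, which is usually not closed. A stable envelope is a canonical way of extending classes from this cell across its boundary. Stable envelopes were introduced in cohomology by Maulik and Okounkov [MO], and then in $K$-theory and elliptic cohomology [O1, AO]. They are the source of geometric $R$-matrices.

In $K$-theory, the extension is determined by asking that its weights at each lower fixed component lie in a prescribed polytope. Uniqueness is easy, but existence is a real constraint once $A$ has rank at least two. Okounkov [O2] proves existence by induction on the cells when $X$ has an attractive line bundle, for example when it has a polarization. Cao, Okounkov, Zhou and Zhou [COZZ] prove it in the presence of a potential, for symmetric GIT quotients and some related varieties. Their construction uses the ambient quotient stack, and they note that it is unclear how to extend the inductive method to critical theories [COZZ, §1.2].

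These maps are expected to come from functors. The idea of constructing the functors from the window categories of [HL, BFK] is due to Halpern-Leistner, Maulik and Okounkov. Their manuscript is listed as an ongoing project in [COZZ, §1.4], and I have not seen it. In rank one, the window theorem gives the functors directly. In higher rank, it bounds the weights of one cocharacter $\sigma$ only. It therefore confines the weights to an unbounded strip, and the resulting object might depend on $\sigma$.

We determine exactly when the weights lie in the required polytope (Theorem 1.3). No polarization, symplectic form or quotient presentation is assumed, and the fixed points need not be isolated.

The proof has two parts. The weights of cohomology with support in a cell show that the cell contributes nothing to certain morphism spaces (§3). Then a convexity argument turns the bound for $\sigma$ into a bound in all directions (§4). This second step is the new one. It replaces the interpolation of $K$-theory classes in [O2], which cannot see weights that cancel in $K$-theory.

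In §6 we apply the theorem to critical $K$-theory, semiorthogonal decompositions, the triangle lemma and flag varieties.

## 1. Statement of the main result

### 1.1. Attracting cells

Let a torus $T$ act on a smooth quasi-projective variety $X$. Let $A\subset T$ be a subtorus with character lattice $M$. The $A$-weights of the normal bundle of $X^A$ cut the real cocharacter space of $A$ into open chambers. Fix a chamber $\mathfrak C$. The letter $\sigma$ always denotes a cocharacter in $\mathfrak C$.

For a component $F$ of $X^A$, write $N_F=N_F^+\oplus N_F^-$ according to the sign of the weights on $\mathfrak C$. Put
$$X_F^+=\{y:\lim_{t\to0}\sigma(t)y\in F\},\qquad X_F^-=\{y:\lim_{t\to\infty}\sigma(t)y\in F\}.$$
These are smooth, locally closed, $T$-stable and independent of $\sigma$. The limit maps $X_F^\pm\to F$ are affine, and their fibres over $x$ are $A$-equivariantly isomorphic to $N^\pm_{F,x}$ ([BB], [MO, §3.2]). We write $p:X_F^+\to F$ for the limit map, and $j$ for the inclusion of $X_F^+$ into any open set in which it is closed.

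As in [O2], **we assume that $X^+=\bigcup_FX_F^+$ is closed in $X$.** This holds whenever $X$ has an equivariant proper map to an affine variety.

Let $\preceq$ be the transitive closure of the relation "$F'$ meets the closure of $X_F^+$". It is a partial order (Lemma 2.1). The unions of cells $X^+_{\preceq F}$ and $X^+_{\prec F}$ are closed. Hence $X_F^+$ is closed in the open set $U_F=X\setminus X^+_{\prec F}$.

### 1.2. Factorizations and their weights

A *potential* is a regular function $W$ on $X$ that is semi-invariant for a character $\chi$ of $T$ trivial on $A$. For a smooth $T$-stable subvariety $Y$, let $D(Y)$ be the derived category of $T$-equivariant coherent factorizations of $W|_Y$; see [BFK, §2.3].

This includes $D^b\mathrm{Coh}^T(Y)$. To obtain it, take $W=0$, replace $T$ by $T\times\mathbb C^*$ with the new factor acting trivially, and let $\chi$ be the second projection.

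Every object $G$ is represented by a factorization of vector bundles. The space $\mathrm{Hom}^\bullet(G,G')$ is the $T$-invariant hypercohomology of the periodic complex $G^\vee\otimes G'$.

If $W(y)=0$, the fibre $G|_y$ is a $\mathbb Z/2$-graded complex of representations of the stabilizer $A_y$. Let $H(G|_y)$ be its cohomology. If $W(y)\neq0$, put $H(G|_y)=0$. Then $H(G|_y)=0$ if and only if $G$ is contractible near $y$. Indeed, a contraction of the fibre lifts to a map $h$ with $dh+hd$ invertible near $y$. So the *support* $\{y:H(G|_y)\neq0\}$ is closed.

On a fixed component there is a weight decomposition $D(F)=\bigoplus_{m\in M}D(F)_m$. Put
$$\mathrm{wt}(G,F)=\{m\in M:(G|_F)_m\neq0\}.$$
This finite set consists of the weights that occur in $H(G|_x)$ for some $x\in F$.

### 1.3. Slopes and stable envelopes

Sums over $w\in N_F^-$ run over the $A$-weights, with multiplicity. Put
$$\delta_F=\tfrac12\sum_{w\in N_F^-}w,\qquad Z_F=\sum_{w\in N_F^-}\left[-\tfrac w2,\tfrac w2\right]\subset M_{\mathbb R}.$$
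The convex hull of the weights of $\bigwedge^\bullet(N_F^-)^\vee$ is $Z_F-\delta_F$.

A *slope* is an element $s\in\mathrm{Pic}^A(X)\otimes\mathbb R$. Let $s_F\in M_{\mathbb R}$ be its weight on $F$. We call $s$ *generic* if
$$(s_{F'}+\delta_{F'})-(s_F+\delta_F)\notin M\qquad\text{whenever }F'\prec F.$$

**Definition 1.1.** Let $E\in D(F)_m$. For each fixed component $F'$ put
$$\Delta_{F'}=\kappa+s_{F'}+Z_{F'},\qquad\text{where }\kappa=\kappa(F,m)=m-\delta_F-s_F.$$
A *stable envelope* of $E$ is an object $G\in D(X)$ such that:

1. $G$ is supported on $X^+_{\preceq F}$;
2. $G$ is equipped with an isomorphism $G|_{U_F}\simeq j_*p^*E$;
3. $\mathrm{wt}(G,F')\subset\Delta_{F'}$ for every $F'\prec F$.

**Remark.** These are the usual $K$-theoretic axioms, imposed on objects. Given a polarization $T^{1/2}$, the convention of [O1, §9.1] with slope $L$ is obtained by taking $s=L-\frac12\det T^{1/2}$ and twisting $E$ by a shifted line bundle on $F$.

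**Example.** Let $X$ be a smooth projective toric surface with its two-dimensional torus. Suppose that an invariant curve $\Gamma$ joins two saddle points $F'\prec F$. This happens for every chamber if $X$ has at least five fixed points.

Let $\lambda\neq0$ be a cocharacter fixing $\Gamma$ pointwise. The derived fibres of $\mathcal O_\Gamma$ along $\Gamma$ have two distinct $\lambda$-weights, and both persist at $F'$ in any extension. But $\Delta_{F'}$ is a segment on which $\lambda$ is constant. So $\mathcal O_F$ has no stable envelope.

The theorem below says that all obstructions are of this kind.

**Definition 1.2.** The triple $(X,A,\mathfrak C)$ is *monotone* if, for every $v\in X_F^+\cap X_{F'}^-$ and every cocharacter $\lambda$ of $A$ fixing $v$,
$$\sum_{w\in N_F^-}|\langle w,\lambda\rangle|\ \le\sum_{w\in N_{F'}^-}|\langle w,\lambda\rangle|.\tag{$*$}$$

It suffices to test points $v$ with a one-dimensional $A$-orbit (Lemma 6.6).

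**Theorem 1.3.** *The following are equivalent.*

*(a) The triple $(X,A,\mathfrak C)$ is monotone.*

*(b) For every choice of $T$, $W$ and $s$, every object of every $D(F)_m$ has a stable envelope.*

*(c) For at least one slope, every $\mathcal O_F$ has a stable envelope in $D^b\mathrm{Coh}^A(X)$.*

*Suppose that these conditions hold and that $s$ is generic. Then stable envelopes are unique up to unique isomorphism, and they define exact fully faithful functors*
$$\mathrm{Stab}^s_{\mathfrak C}:D(F)_m\longrightarrow D(X).$$
*These functors can be computed by window extension for any $\sigma\in\mathfrak C$.*

**Remark.** The necessity of $(*)$ concerns objects. We do not claim that it is necessary for the existence of stable envelopes in $K$-theory alone.

## 2. The order on fixed components

Choose a $T$-equivariant locally closed embedding $X\subset\mathbb P(V)$. For $y\in\mathbb P(V)$, let $c(y)$ be the smallest $\sigma$-weight occurring in $y$. This function has a constant value $c(F)$ on $X_F^+$.

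**Lemma 2.1.** *If $F'\preceq F$ and $F'\neq F$, then $c(F')>c(F)$. The set $X^+_{\preceq F}$ is closed. If $X_F^+\cap X_{F'}^-$ contains a point that is not $A$-fixed, then $F'\prec F$.*

*Proof.* The set $\{c\ge c(F)\}$ is closed, and the limit map is a morphism on $\{c=c(F)\}$. So a fixed point $y$ in the closure of $X_F^+$ either has $c(y)>c(F)$ or lies in $F$. This proves the first assertion.

A point in the closure of $X_F^+$ belongs to $X^+$, and its limit lies in the same closure. This proves the second.

For the third, $F'$ meets the closure of $X_F^+$. Moreover $c(F)$ and $c(F')$ are the smallest and largest $\sigma$-weights of the given point, so they differ. ∎

In particular, $\mathcal O(1)$ has different weights on distinct comparable components. Generic slopes therefore exist and are dense.

**Lemma 2.2.** *Let $v\in X_F^+\cap X_{F'}^-$ have limits $v^+\in F$ and $v^-\in F'$, and let $\lambda$ fix $v$.*

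1. *An $A$-equivariant vector bundle has the same $\lambda$-weights at $v$, $v^+$ and $v^-$. In particular $\langle s_F-s_{F'},\lambda\rangle=0$.*
2. *For $G\in D(X)$, every $\lambda$-weight of $H(G|_v)$ occurs in both $H(G|_{v^+})$ and $H(G|_{v^-})$.*

*Proof.* The closure $\Gamma$ of the $\sigma$-orbit of $v$ is connected and is fixed pointwise by $\lambda$. This gives (1). The restriction $G|_\Gamma$ splits according to $\lambda$-weights, and each summand has closed $\sigma$-stable support. This gives (2). ∎

## 3. Cohomology with support in a cell

Let $U\subset X$ be a $T$-stable open set containing $S=X_F^+$ as a closed subset. Let $N_S$ be the normal bundle of $S$, of rank $d$, so that $N_S|_F=N_F^-$. Put
$$\eta_F=-\langle2\delta_F,\sigma\rangle.$$
This is the length of the interval $\sigma(Z_F)$.

The description of the weights of cohomology with support in a cell goes back to Kempf [Ke, §11]. It is used to discard the contributions of strata by Teleman [Te], and of Białynicki-Birula cells by Tchoudjem [Tc, §7]. We need the following form of that argument; compare [HL].

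**Lemma 3.1.** *Let $G,G'\in D(U)$. Suppose that $\langle m'-m,\sigma\rangle<\eta_F$ for all $m\in\mathrm{wt}(G,F)$ and $m'\in\mathrm{wt}(G',F)$. Then restriction gives an isomorphism*
$$\mathrm{Hom}^\bullet_U(G,G')\simeq\mathrm{Hom}^\bullet_{U\setminus S}(G,G').$$

*Proof.* Put $\mathcal E=G^\vee\otimes G'$. It suffices to show that
$$R\Gamma_S(U,\mathcal E)=R\Gamma\big(U,\mathcal E\otimes\mathcal H^d_S(\mathcal O)\big)[-d]$$
has no $\sigma$-invariants.

The filtration by pole order has quotients $\mathcal E|_S\otimes\mathrm{Sym}^kN_S\otimes\det N_S$. Push each quotient forward by $p$, and filter it by powers of the ideal of $F$ in $S$. This second filtration is finite in each $\sigma$-weight, because the ideal has negative weights. Its quotients are
$$\mathcal E|_F\otimes\mathrm{Sym}^l(N_F^+)^\vee\otimes\mathrm{Sym}^kN_F^-\otimes\det N_F^-.$$

The product of the last three factors has $\sigma$-weights at most $-\eta_F$. So the invariant part involves only summands $(G|_F)_m^\vee\otimes(G'|_F)_{m'}$ with $\langle m'-m,\sigma\rangle\ge\eta_F$. By hypothesis, one factor of each such summand is locally contractible. The invariant part is therefore acyclic. ∎

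Removing all the cells, one at a time from the bottom, gives the following.

**Corollary 3.2.** *Let $G,G'\in D(X)$, one of them supported on $X^+$. If the hypothesis of Lemma 3.1 holds at every fixed component, then $\mathrm{Hom}^\bullet(G,G')=0$.*

We also use the window theorem. For complexes it is [HL, Theorem 2.10 and Amplification 2.11]. For factorizations see [BFK, §§3.2–3.4].

**Theorem 3.3.** *Let $a\in\mathbb R$. Let $\mathcal W_a\subset D(U)$ consist of the objects whose $\sigma$-weights on $F$ lie in $[a,a+\eta_F)$.*

1. *Restriction $\mathcal W_a\to D(U\setminus S)$ is an equivalence.*
2. *The functor $j_*p^*$ is fully faithful on the objects of $D(F)$ of any one $\sigma$-weight.*
3. *The images in (2), together with $\mathcal W_a$, form a semiorthogonal decomposition of $D(U)$.*

In particular, $D(U)\to D(U\setminus S)$ is a Verdier localization whose kernel is generated by $j_*p^*D(F)$.

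Finally, for $K\in D(S)$,
$$j^*j_*K\ \text{ has a finite filtration with quotients }\ K\otimes\textstyle\bigwedge^kN_S^\vee[k].\tag{1}$$
To see this, restrict a finite resolution of $j_*K$ by locally free factorizations, and take its canonical truncations. It follows that $\mathrm{wt}(j_*p^*E,F)\subset\Delta_F$ for $E\in D(F)_m$.

## 4. Newton polytopes at a repelling point

For a polytope $P\subset M_{\mathbb R}$, put $h_P(\lambda)=\max_{\mu\in P}\langle\mu,\lambda\rangle$. Let $P^\lambda$ be the face on which the maximum is attained. For small $\nu$,
$$h_P(\lambda+\nu)=h_P(\lambda)+h_{P^\lambda}(\nu).\tag{2}$$

**Lemma 4.1.** *Let $f\ge0$ be a continuous function on a real vector space. If $f$ is convex near every point where it is positive, then $f$ is convex.*

*Proof.* Restrict $f$ to a segment. Let $\ell\ge0$ be the affine function with the same values at the endpoints. Suppose that $f-\ell$ has a positive maximum. At a maximum point we have $f>0$, so $f-\ell$ is convex nearby, and hence constant nearby. The set of maximum points is then open and closed in the segment, but misses the endpoints. This is impossible. ∎

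Zonotopes also define the windows of Špenko–Van den Bergh [SV] and Halpern-Leistner–Sam [HS]. The next proposition detects membership in such a window from one cocharacter and from the fibres away from the origin.

**Proposition 4.2.** *Let $N$ be a representation of $A$ whose weights $w_1,\dots,w_d$ are negative on $\sigma$. Let $\Delta$ be any translate of $\sum_i[-w_i/2,w_i/2]$. Let $G$ be an $A$-equivariant $\mathbb Z/2$-graded complex of vector bundles on $N$. Assume:*

*(i) if a cocharacter $\lambda$ fixes a point $v\neq0$, then every $\lambda$-weight of $H(G|_v)$ is at most $h_\Delta(\lambda)$;*

*(ii) every weight $\mu$ of $H(G|_0)$ satisfies $\min\sigma(\Delta)\le\langle\mu,\sigma\rangle<\max\sigma(\Delta)$.*

*Then every weight of $H(G|_0)$ lies in $\Delta$.*

*Proof.* We may assume that $H(G|_0)\neq0$. Let $P$ be the convex hull of its weights, and put $e=h_P-h_\Delta$. We must show that $e\le0$.

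**Step 1: if $e(\lambda)>0$, then $\Delta^\lambda$ is a Minkowski summand of $P^\lambda$.**

The normal fans of $P$ and $\Delta$ are rational. After perturbing and rescaling $\lambda$, without changing the two faces, we may assume that it is a cocharacter.

Let $I=\{i:\langle w_i,\lambda\rangle=0\}$. The fixed space $N^\lambda$ has coordinates of weights $u_i=-w_i$, for $i\in I$. The face $\Delta^\lambda$ is a translate of $\sum_{i\in I}[0,u_i]$.

Let $C$ be the summand of $G|_{N^\lambda}$ of $\lambda$-weight $h_P(\lambda)$. The weights of $H(C|_0)$ have convex hull $P^\lambda$. Since $h_P(\lambda)>h_\Delta(\lambda)$, assumption (i) shows that $C$ is locally contractible away from $0$. So the cohomology $H(C)$ of $C$, viewed as a complex of $\mathbb C[N^\lambda]$-modules, is finite dimensional.

Tensor $C$ with the Koszul resolution of the origin, and filter by Koszul degree. This finite filtration gives an $A$-equivariant spectral sequence
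$$E_1=H(C)\otimes\textstyle\bigwedge^\bullet(N^\lambda)^\vee\ \Longrightarrow\ H(C|_0),$$
whose differentials change the Koszul degree. In particular $H(C)\neq0$. If $Q$ is the convex hull of its weights, then
$$P^\lambda\subset Q+\sum_{i\in I}[0,u_i].$$

Take a vertex of the right side, and a general linear form $\nu$ that is maximal at this vertex. There is only one way to write the vertex as $q+\sum_{i\in J}u_i$ with $q\in Q$ and $J\subset I$. Indeed, $q$ must maximize $\nu$ on $Q$, and $J$ must be $\{i\in I:\langle u_i,\nu\rangle>0\}$.

The corresponding weight space of $E_1$ is thus nonzero and lies in the single Koszul degree $|J|$. It survives. Hence
$$P^\lambda=Q+\sum_{i\in I}[0,u_i].$$

**Step 2: the function $f=\max(e,0)$ is convex.**

Suppose that $e(\lambda)>0$. By Step 1 we can write $P^\lambda=Q'+\Delta^\lambda$ for a polytope $Q'$. By (2),
$$e(\lambda+\nu)=e(\lambda)+h_{Q'}(\nu)$$
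for small $\nu$. So $f$ is convex near $\lambda$, and Lemma 4.1 applies.

**Step 3: $f=0$.**

The function $f$ is convex and positively homogeneous, hence subadditive. By (ii), $e(-\sigma)\le0$ and $e(\sigma)<0$. So $f$ vanishes at $-\sigma$ and on a neighbourhood of $\sigma$. For any $\lambda$ and large $t$,
$$f(\lambda)\le t\,f(\sigma+\lambda/t)+t\,f(-\sigma)=0.$$
Thus $h_P\le h_\Delta$, that is, $P\subset\Delta$. ∎

## 5. Proof of the main theorem

The implication (b) ⇒ (c) is clear.

### 5.1. Necessity

Assume (c), and let $G$ be a stable envelope of $\mathcal O_F$. Let $v$ and $\lambda$ be as in Definition 1.2. We may assume that $v$ is not $A$-fixed, so that $F'\prec F$.

Near $v$, the object $G$ is the structure sheaf of $S=X_F^+$. Hence $H(G|_v)=\bigwedge^\bullet N_{S,v}^\vee$. The $\lambda$-weights of $N_S$ are constant on the connected $\lambda$-fixed set $\sigma(\mathbb C^*)v\cup\{v^+\}$, so they are those of $N_F^-$. Both endpoints of the interval $\lambda(\Delta_F)$ therefore occur as weights of $H(G|_v)$.

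By Lemma 2.2, they also occur at $v^-\in F'$. Axiom (3) gives $\lambda(\Delta_F)\subset\lambda(\Delta_{F'})$. Comparing lengths gives $(*)$.

### 5.2. Existence

Assume (a). Let $s$ be any slope and let $E\in D(F)_m$. Choose $\sigma\in\mathfrak C$.

Number the components below $F=F_0$ as $F_1,\dots,F_n$, so that $F_i\prec F_k$ implies $i>k$. The sets
$$U_0=U_F,\qquad U_i=U_{i-1}\cup X_{F_i}^+$$
are open. The cell $X_{F_i}^+$ is closed in $U_i$, and $U_n=X$.

Start with $j_*p^*E$ on $U_0$. Extend it from $U_{i-1}$ to $U_i$ by Theorem 3.3, with $a=\min\sigma(\Delta_{F_i})$. We obtain an object $G\in D(X)$ that satisfies axioms (1) and (2), and such that
$$\min\sigma(\Delta_{F_i})\le\langle\mu,\sigma\rangle<\max\sigma(\Delta_{F_i})\qquad\text{for }i\ge1,\ \mu\in\mathrm{wt}(G,F_i).\tag{3}$$

We show by induction on $i$ that $\mathrm{wt}(G,F_i)\subset\Delta_{F_i}$. For $i=0$, this follows from the filtration (1).

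Let $i\ge1$ and $x\in F_i$. We may assume that $W(x)=0$. Identify the fibre of $X_{F_i}^-\to F_i$ over $x$ with the representation $N=N^-_{F_i,x}$. Since $W$ is $A$-invariant, it vanishes on $N$. So $G|_N$ is a $\mathbb Z/2$-graded complex. We apply Proposition 4.2 to it, with $\Delta=\Delta_{F_i}$. Assumption (ii) is the inequality (3).

To check (i), let $v\in N\setminus\{0\}$ be fixed by $\lambda$, and let $b$ be a $\lambda$-weight of $H(G|_v)$. Then $v$ is in the support of $G$, so $v\in X_{F_k}^+$ for some $k$. By Lemma 2.1, $F_i\prec F_k$, so $k<i$. By Lemma 2.2(2), the weight $b$ occurs at $v^+\in F_k$. The induction hypothesis gives
$$b\le\langle\kappa+s_{F_k},\lambda\rangle+\tfrac12\sum_{w\in N_{F_k}^-}|\langle w,\lambda\rangle|.$$
Now replace $F_k$ by $F_i$ on the right. The first term is unchanged, by Lemma 2.2(1). The second does not decrease, by $(*)$. Hence $b\le h_{\Delta_{F_i}}(\lambda)$, which is (i).

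So the weights of $H(G|_x)$ lie in $\Delta_{F_i}$ for every $x\in F_i$. This completes the induction and proves (b).

### 5.3. Uniqueness and functoriality

Now let $s$ be generic. For a given $\sigma\in\mathfrak C$, consider the condition

$(3_\sigma)$ for $F'\prec F$ and $\mu\in\mathrm{wt}(G,F')$, the number $\langle\mu,\sigma\rangle$ lies strictly between the endpoints of $\sigma(\Delta_{F'})$.

The extreme values of $\sigma$ on $\Delta_{F'}$ are attained only at the points $\kappa+s_{F'}\pm\delta_{F'}$. By genericity these points are not in $M$. So axiom (3) implies $(3_\sigma)$ for every $\sigma\in\mathfrak C$.

Let $G,G'$ satisfy axioms (1), (2) and $(3_\sigma)$ for $E,E'\in D(F)_m$. Lemma 3.1 applies at each $F'\prec F$. Together with Theorem 3.3(2), it gives
$$\mathrm{Hom}^\bullet_X(G,G')\simeq\mathrm{Hom}^\bullet_{U_F}(j_*p^*E,j_*p^*E')\simeq\mathrm{Hom}^\bullet_F(E,E').\tag{4}$$
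In particular, **axioms (1), (2) and $(3_\sigma)$, for a single $\sigma$, characterize the stable envelope** up to unique isomorphism.

The stable envelopes of objects of $D(F)_m$ form a triangulated subcategory of $D(X)$. By (4) and §5.2, restriction to $U_F$ identifies it with $j_*p^*D(F)_m$. The inverse equivalence defines $\mathrm{Stab}^s_{\mathfrak C}$. This proves Theorem 1.3. ∎

We extend $\mathrm{Stab}^s_{\mathfrak C}$ to $D(X^A)$ by summing over components and weights.

### 5.4. Supports

Call a closed $T$-stable set $\Sigma\subset X$ *saturated* if it contains every point of $X^+$ whose limit lies in $\Sigma$. The following refines axiom (1).

**Proposition 5.1.** *Assume monotonicity, and let $s$ be generic. If $E$ is supported in a saturated set $\Sigma$, then so is $G=\mathrm{Stab}^s_{\mathfrak C}(E)$.*

*Proof.* We may take $E\in D(F)_m$. The cells of $X\setminus\Sigma$ are the nonempty sets $X_{F'}^+\setminus\Sigma=p^{-1}(F'\setminus\Sigma)$. The object $G$ vanishes on $U_F\setminus\Sigma$ and satisfies $(3_\sigma)$. Lemma 3.1, applied in $X\setminus\Sigma$, shows that $G|_{X\setminus\Sigma}$ has no nonzero endomorphisms. ∎

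## 6. Applications

From now on, slopes are generic.

### 6.1. Symmetric varieties and critical $K$-theory

Call the action *quasi-symmetric* if, for each $F$ and each line in $M_{\mathbb R}$ through the origin, the weights of $N_F$ on that line sum to zero. This holds if the weights are invariant under $w\mapsto-w$. Examples are varieties with an $A$-invariant symplectic form, and symmetric quiver varieties with a self-dual action as in [COZZ].

**Corollary 6.1.** *A quasi-symmetric action is monotone. It therefore has categorical stable envelopes, for every potential and every chamber with closed attracting set.*

*Proof.* For $x\in F$, quasi-symmetry gives
$$\sum_{w\in N_F^-}|\langle w,\lambda\rangle|=\tfrac12\sum_{w\in T_xX}|\langle w,\lambda\rangle|.$$
By Lemma 2.2(1), the right side is the same at $v^+$ and $v^-$. So $(*)$ is an equality. ∎

Write $K^T(Y,W)$ for the Grothendieck group of $D(Y)$.

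**Corollary 6.2.** *For every monotone triple and every potential, there is a $K^T(\mathrm{pt})$-linear stable envelope*
$$K^T(X^A,W)\longrightarrow K^T(X,W).$$
*It sends a class $\gamma$ of weight $m$ on $F$ to a class that is supported on $X^+_{\preceq F}$, restricts on $F$ to $\gamma\cdot\sum_k(-1)^k\bigwedge^k(N_F^-)^\vee$, and has its weights on each $F'\prec F$ in $\Delta_{F'}$.*

*Proof.* Pass to Grothendieck groups in Theorem 1.3, and use the filtration (1). Linearity holds because twisting by a character of $T$ preserves Definition 1.1. ∎

**Remark.** For coherent sheaves one also obtains a kernel. Apply the theorem to $X\times F$ and the structure sheaf of the diagonal of $F\times F$. By Proposition 5.1, the resulting object $\mathcal S$ is supported on the smallest saturated set containing the diagonal. This is the full attracting correspondence of [O2].

Suppose that $X$ is equivariantly proper over an affine variety $X_0$. Then this support lies in the saturated set $X\times_{X_0/\!/A}F$, which is proper over $X$. By base change, the integral transform of $E$ with kernel $\mathcal S$ satisfies the three axioms. So it equals $\mathrm{Stab}^s_{\mathfrak C}(E)$.

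### 6.2. Semiorthogonal decompositions

Let $\mathcal A_{F,m}=\mathrm{Stab}^s_{\mathfrak C}(D(F)_m)$.

**Theorem 6.3.** *For a monotone triple, the categories $\mathcal A_{F,m}$ generate the category of objects of $D(X)$ supported on $X^+$. If $(F,m)\neq(F',m')$, then*
$$\mathrm{Hom}^\bullet(\mathcal A_{F,m},\mathcal A_{F',m'})=0$$
*unless $\kappa(F',m')-\kappa(F,m)$ is positive on all of $\mathfrak C$.*

*Proof.* Write $\kappa,\kappa'$ for the two vectors. At any component $F''$, the weight differences in Lemma 3.1 are at most $\eta_{F''}+\langle\kappa'-\kappa,\sigma\rangle$.

Suppose that $\kappa'\neq\kappa$ and that $\kappa'-\kappa$ is not positive on $\mathfrak C$. As $\mathfrak C$ is open, $\kappa'-\kappa$ is negative on some $\sigma$. Corollary 3.2 applies.

If $\kappa'=\kappa$, then $F\neq F'$. Each $F''$ differs from one of them, so the bound is strict by axiom (1) and $(3_\sigma)$. Again Corollary 3.2 applies.

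For generation, filter $X^+$ by closed sets $\Sigma_i$, adding one cell $X_F^+$ at a time. By Theorem 3.3, $D(X)\to D(X\setminus\Sigma_{i-1})$ is a Verdier localization. It sends the $\mathcal A_{F,m}$ onto the categories $j_*p^*D(F)_m$, which generate the objects supported on $X_F^+$. Induction on $i$ finishes the proof. ∎

**Theorem 6.4.** *Suppose that the action is quasi-symmetric, that the attracting sets of $\mathfrak C$ and $-\mathfrak C$ are closed, and that $s$ is generic for both. If $E\in D(F)$ and $E'\in D(F')$ with $F\neq F'$, then*
$$\mathrm{Hom}^\bullet\big(\mathrm{Stab}^s_{-\mathfrak C}E,\ \mathrm{Stab}^s_{\mathfrak C}E'\big)=0.$$

*Proof.* We may assume that $E$ and $E'$ have pure weights. Let $\kappa,\kappa'$ be their vectors, for their respective chambers. The zonotopes $Z_{F''}$ are the same for both chambers. Since $F\neq F'$, the weight differences at every $F''$ are strictly less than $\eta_{F''}+\langle\kappa'-\kappa,\sigma\rangle$, and likewise for $-\sigma$. Apply Corollary 3.2 with $\sigma$ if $\langle\kappa'-\kappa,\sigma\rangle\le0$, and with $-\sigma$ otherwise. ∎

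### 6.3. The triangle lemma

Let $A'\subset A$ be a subtorus, and let $\mathfrak C'$ be a chamber for $A'$ contained in the closure of $\mathfrak C$. Assume that $(X,A,\mathfrak C)$ and $(X,A',\mathfrak C')$ are monotone with closed attracting sets, and that $s$ is generic for both.

Let $Y$ be the component of $X^{A'}$ containing $F$, and let $N_Y^-$ be its repelling normal bundle. Put $s'=s|_Y+\frac12\det N_Y^-$.

**Theorem 6.5.** *The action of $A$ on $Y$ is monotone, and $s'$ is generic. For $E\in D(F)$ there is a natural isomorphism*
$$\mathrm{Stab}^s_{X,\mathfrak C}(E)\simeq\mathrm{Stab}^s_{X,\mathfrak C'}\big(\mathrm{Stab}^{s'}_{Y,\mathfrak C}(E)\big).$$

*Proof.* The attracting set of $Y$ is $Y\cap X^+$, which is closed. For $F'\subset Y$ we have $N_{F'}^-=N^-_{F'/Y}\oplus N_Y^-|_{F'}$. By Lemma 2.2(1), the second summand contributes equally to both sides of $(*)$. So $Y$ is monotone. The vectors $s_{F'}+\delta_{F'}$ are the same for $(Y,s')$ as for $(X,s)$, so $s'$ is generic.

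Take $E$ of weight $m$, and put $K=\mathrm{Stab}^{s'}_{Y,\mathfrak C}(E)$. Its summand of $A'$-weight $m|_{A'}$ is itself a stable envelope of $E$. So $K$ has pure $A'$-weight. Let $G=\mathrm{Stab}^s_{X,\mathfrak C'}(K)$. We check the characterization of §5.3. Fix a cocharacter $\sigma'\in\mathfrak C'$.

*Axiom (1).* Suppose that the $\sigma'$-limit $y'$ of a point $y$ lies in $X_{F'}^+$, with $\sigma$-limit $y''$. An $A$-stable affine neighbourhood of $y''$ contains $y'$ and $y$. Embedding it in a representation shows that $y''$ is the limit of $y$ under $\sigma+n\sigma'$ for large $n$. Hence $y\in X_{F'}^+$. So $X^+_{\preceq F}$ is saturated for $\mathfrak C'$, and it contains the support of $G$ by Proposition 5.1.

*Axiom (2).* Let $p_Y$ be the $\mathfrak C'$-limit map to $Y$. Then $X_F^+=p_Y^{-1}(Y_F^+)$. One inclusion was just proved, and the other follows from the linear description of the fibres of $X_F^+\to F$. By flat base change, $G\simeq j_*p^*E$ on a neighbourhood of $X_F^+$. On $U_F$ both objects are supported on $X_F^+$, so the isomorphism extends to $U_F$.

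*Condition $(3_\sigma)$.* Let $F'\prec F$. If $F'\subset Y$, axiom (3) for $K$ and the filtration (1) give $\mathrm{wt}(G,F')\subset\Delta_{F'}$. Here the shift in $s'$ makes the centres of the polytopes agree.

Otherwise $F'$ lies in another component $Y'$ of $X^{A'}$. The image of $\Delta_{F'}$ in the character space of $A'$ is the polytope attached to $Y'$ and $K$. So the $\sigma'$-weights of $G|_{F'}$, if there are any, lie strictly inside $\sigma'(\Delta_{F'})$. These finitely many strict inequalities persist for $\sigma\in\mathfrak C$ whose direction is close to that of $\sigma'$.

Thus $G$ satisfies $(3_\sigma)$ for some $\sigma$, and the theorem follows from (4). ∎

### 6.4. The case of flag varieties

**Lemma 6.6.** *It suffices to check $(*)$ when the orbit $Av$ is a curve.*

*Proof.* Let $v$ and $\lambda$ be as in Definition 1.2. The closure of $Av$ in $\mathbb P(V)$ is a projective toric variety fixed pointwise by $\lambda$. Choose $\sigma\in\mathfrak C$ nonconstant on every edge of its polytope.

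A $\sigma$-monotone edge path gives fixed points $y_0=v^-,y_1,\dots,y_k=v^+$ and invariant curves $\Gamma_i$. A general point of $\Gamma_i$ tends to $y_{i-1}$ at infinity and to $y_i$ at zero.

If $y_{i-1}\in X$, then this general point lies in $X$, because $X$ is open in its closure. It then lies in $X^+$, because $X^+$ is closed and contains $Av$. So $y_i\in X$. Hence the whole chain lies in $X$, and $(*)$ for $v$ follows from $(*)$ along the curves $\Gamma_i$. ∎

**Proposition 6.7.** *Let $X$ be a flag variety of a semisimple group, and let $A$ be a maximal torus. Then every chamber is monotone.*

*Proof.* Choose positive roots using a regular $\sigma\in\mathfrak C$. The tangent weights at a fixed point $x$ form a set of roots $\Phi_x=\{\beta:\langle\beta,\nu\rangle<0\}$, for some cocharacter $\nu$.

An invariant curve attracted to $x$ has a positive tangent weight $\alpha\in\Phi_x$. Its other end is $x'=r_\alpha x$, where $r_\alpha$ is the reflection, and $\Phi_{x'}=r_\alpha\Phi_x$.

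Let $\beta\in\Phi_x$ be negative. If $r_\alpha\beta$ is negative, send $\beta$ to $r_\alpha\beta\in\Phi_{x'}$. Otherwise $r_\alpha\beta=\beta+k\alpha$ with $k>0$. Then $r_\alpha\beta\in\Phi_x$, so $\beta\in\Phi_{x'}$, and we send $\beta$ to itself.

This map is injective, because the sign after applying $r_\alpha$ distinguishes the two kinds of image. It takes repelling weights at $x$ to repelling weights at $x'$, and it preserves the pairing with any $\lambda$ such that $\langle\alpha,\lambda\rangle=0$. This proves $(*)$. ∎

So monotonicity is strictly weaker than quasi-symmetry. For example, $\mathbb P^2$ with the maximal torus of $\mathrm{PGL}_3$ has categorical stable envelopes, although it is the first example given in [O2, §2.1] of an action with no attractive line bundle.
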